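\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Sym}{Sym}
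\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rank}{rank}

\newcommand{\pf}{\noindent{\bf Proof}\hspace{.1in}}
\newcommand{\qed}{\mbox{\rule{1.2mm}{3mm}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\begin{document}

\title{The birational types of the moduli spaces of sheaves\\ on rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective rational surface over $\CC$, and let $H$ be an ample divisor. We prove that every irreducible component of a moduli space of $H$-stable torsion-free sheaves on $X$ is birational to the space of $p$-tuples of $n\times n$ matrices up to simultaneous conjugation. Here $n$ divides the class of the sheaves in the Grothendieck group. There is no condition on $H$, on the rank or on the Chern classes, and the component may be obstructed.

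In particular, every component is rational if the class is primitive or if the rank is at most four. When $K_X\cdot H<0$, we also determine $n$ and $p$.

\vspace{.1in}\noindent
Keywords: moduli of sheaves, rational surface, rationality, matrix invariants.

\noindent
MSC: 14J60, 14E08, 14D23.
\end{abstract}

\section{Introduction}

\subsection{Preliminary}

\subsubsection{The rationality problem and the purpose of this paper}

Let $X$ be a smooth projective rational surface over $\CC$. An old problem asks whether the moduli spaces of stable sheaves on $X$ are rational.

For $X=\PP^2$, the case of rank two was studied by Barth \cite{ba}, Hulek \cite{hu}, Ellingsrud--Str\o{}mme \cite{es1} and Maeda \cite{ma}, among others. Katsylo \cite{ka} related the case of higher rank and $c_1=0$ to invariants of matrices. Schofield \cite{s2} then showed that every moduli space of vector bundles on $\PP^2$ is birational to a space of tuples of matrices up to conjugation. He used his theorem of the same form for representations of quivers \cite{s1}.

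For the other rational surfaces, the results known to us are partial. In rank two, Ballico \cite{bal} and G\"ottsche \cite{go} obtained results on unirationality and rationality, and Costa and Mir\'o-Roig \cite{cm2} proved rationality for large $c_2$. In higher rank, rationality was proved on Hirzebruch surfaces under numerical conditions by Costa and Mir\'o-Roig \cite{cm1}, and on del Pezzo surfaces under a coprimality condition by Yoshioka \cite{yo}. Walter \cite{wa} proved irreducibility and unirationality when $H\cdot(K_X+F)<0$, where $F$ is the fiber of a ruling. For a general polarization, the moduli space can have components of different dimensions (Coskun--Huizenga \cite{ch}).

Our purpose is to treat all rational surfaces, all polarizations and all components together. We proceed as follows:
\begin{itemize}
\item We introduce a class of stacks with an explicit birational normal form. We prove that it is closed under taking affine bundles modeled on bimodules.
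\item We show that every component of the stack of torsion-free sheaves on $X$ belongs to this class.
\item We compute the size of the matrices in the normal form when $K_X\cdot H<0$.
\end{itemize}

\subsubsection{Some notation}

The map $(\rank,c_1,\chi)$ identifies the Grothendieck group $K(X)$ with $\ZZ\oplus\Pic(X)\oplus\ZZ$. The Euler form $\chi(E,E')=\sum(-1)^i\dim\Ext^i(E,E')$ on $K(X)$ is unimodular. For $v\in K(X)$ of positive rank, let $h(v)$ be the largest integer $h$ such that $v\in h\cdot K(X)$. It divides the rank. We call $v$ primitive if $h(v)=1$.

Let $M_H(v)$ be the moduli space of Gieseker $H$-semistable sheaves of class $v$, and let $M^s_H(v)$ be its stable locus. A {\em component} of a scheme or a stack always means an irreducible component with its reduced structure.

Let $\Mat_n$ be the space of $n\times n$ matrices. We put
\[
 Z(n,p):=\Mat_n^{\,p}/\!/GL_n,
\]
where the action is simultaneous conjugation. We use this notation for $n=1$, $p\geq 0$ and for $n\geq 2$, $p\geq 2$. In these cases $\dim Z(n,p)=(p-1)n^2+1$.

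\subsection{The main results}

\subsubsection{The birational types of the components}

\begin{thm}[Theorem \ref{thm;main}]\label{thm;A}
Let $X$ be a smooth projective rational surface over $\CC$, let $H$ be any ample divisor, and let $v\in K(X)$ be any class of positive rank. Every component of $M^s_H(v)$ is birational to $Z(n,p)$ for some divisor $n$ of $h(v)$ and some $p$.
\end{thm}

The proof uses only that stability is an open condition and that stable sheaves are simple. So the same statement holds for slope stability and for twisted stability.

\subsubsection{Rationality}

The variety $Z(n,p)$ is rational for $n\leq 4$ (Procesi \cite{pr}, Formanek \cite{fo}). It is stably rational if $n$ divides $420$ (see Bessenrodt--Le Bruyn \cite{bl}). This gives the following.

\begin{cor}[subsection \ref{subsection;rational}]\label{cor;B}
Let $X$, $H$ and $v$ be as in Theorem {\rm\ref{thm;A}}, and let $M$ be a component of $M_H^s(v)$.
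\begin{enumerate}
\item $M$ is unirational. It is stably rational if $h(v)$ divides $420$.
\item $M$ is rational if $h(v)\leq 4$, in particular if $v$ is primitive.
\item $M$ is rational if a universal sheaf exists over some dense open subset of $M$.
\item If $\rank(v)\leq 4$, every component of $M_H(v)$ is rational.
\end{enumerate}
\end{cor}

\subsubsection{The size of the matrices}

\begin{thm}[Theorem \ref{thm;size}]\label{thm;C}
Assume that $K_X\cdot H<0$, and put $h:=h(v)$. Every component of $M^s_H(v)$ is birational to
\[
 Z\bigl(h,\;1-\chi(v,v)/h^2\bigr).
\]
\end{thm}

Every rational surface has an ample divisor with $K_X\cdot H<0$. For such a divisor, the cases left undecided by Corollary \ref{cor;B} are thus equivalent to cases of the classical rationality problem for matrix invariants. We make no contribution to that problem.

\begin{rem}
The rank must be positive. Blow up ten points on a smooth plane cubic, and let $C$ be its strict transform. Since $C^2<0$, the line bundles of a fixed degree on $C$ form a component of a moduli space of stable sheaves. This component is an elliptic curve.
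\end{rem}

\subsubsection{The method}

The main tool is Theorem \ref{thm;reduction}. It extends the theorem of Schofield \cite{s1} to a setting in which the automorphism groups are not reductive and the actions are affine. Its proof is a birational version of the reduction algorithm for matrix problems (see Drozd \cite{dr} and Sergeichuk \cite{se}), and it does not use \cite{s1} or \cite{s2}. The idea of keeping track of vector bundles of weight one is due to King and Schofield \cite{ks,s1}.

To apply the theorem, we decompose a general sheaf with respect to a ruling. We use the filtration by the splitting type on the general fiber, as in Brosius \cite{br}. We use elementary transformations along exceptional curves, as in Walter \cite{wa}.

\section{Preliminary}

All stacks are algebraic and locally of finite type over $\CC$. A point means a $\CC$-point. To {\em shrink} an integral stack is to replace it by a dense open substack of finite type.

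\subsection{Linear stacks}\label{subsection;linear}

A {\em linear stack} is an integral stack $\cX$ of finite type with the following data:
\begin{itemize}
\item a vector bundle $\cR$ of associative unital algebras on $\cX$;
\item an isomorphism of the group scheme of units $\cR^{\times}$ with the inertia group scheme of $\cX$.
\end{itemize}
We allow $\cR=0$, so a variety is a linear stack. A product of linear stacks is linear. We write $\cX\sim\cY$ if $\cX$ and $\cY$ have dense open substacks which are isomorphic compatibly with these data. Everything below is up to $\sim$. So we also call a stack linear if it becomes linear after shrinking.

For example, a component of the stack $\Coh(X)$ of coherent sheaves on $X$ is linear. The fiber of $\cR$ at a general sheaf $E$ is $\End(E)$.

We use rigidification \cite[Theorem A.1]{aov}: for a flat finitely presented subgroup scheme $G$ of the inertia of a stack, there is a gerbe from this stack to another one whose relative inertia is $G$. Vector bundles and affine bundles on which $G$ acts trivially descend along this gerbe. Taking $G=\cR^\times$, we see that a linear stack is, after shrinking, a gerbe over an affine variety. This has two consequences.
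\begin{description}
\item[(a)] A vector bundle on which the inertia acts trivially becomes trivial after shrinking.
\item[(b)] Suppose that the fibers of $\cR$ are semisimple. Then the inertia is reductive, so after shrinking the higher cohomology of vector bundles vanishes. Hence every affine bundle has a section.
\end{description}

After shrinking, the radicals of the fibers of $\cR$ form a subbundle $\cN$, namely the kernel of the trace form. Let $\overline{\cX}$ be the rigidification of $\cX$ along $1+\cN$. It is a linear stack with algebra $\cR/\cN$. This construction is compatible with $\sim$ and with products.

A morphism $\cY\to\cX$ of linear stacks is a {\em nilpotent extension} if it is a gerbe and the map on inertia comes from a surjection of algebras with nilpotent kernel. In this case $\cY\to\overline{\cX}$ is a gerbe whose relative inertia is the unipotent radical. Hence $\overline{\cY}\sim\overline{\cX}$.

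\subsection{Bimodules and affine bundles}

A {\em bimodule} on a linear stack $\cX$ is a vector bundle $\cW$ with commuting $\cO_{\cX}$-linear left and right actions of $\cR$, such that the inertia acts by $w\mapsto gwg^{-1}$. A global section of a bimodule is invariant under the inertia. Hence it commutes with $\cR$. We call $\cW\neq0$ {\em simple} if it has no proper non-zero sub-bimodule over any dense open substack.

Let $\cW\subset\widetilde{\cW}$ be bimodules with locally free quotient, and let $s$ be a global section of $\widetilde{\cW}/\cW$. The inverse image $\cA$ of $s$ in the total space $\Tot(\widetilde{\cW})$ is called an {\em affine bimodule bundle modeled on $\cW$}. The total space $\Tot(\cW)$ is an example.

Let $a$ be a point of $\cA$ over $x\in\cX$. Since $s$ commutes with $\cR$, we have
\begin{equation}\label{eq;comm}
 [r,a]:=ra-ar\in\cW_x\qquad(r\in\cR_x).
\end{equation}
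The automorphism group of $a$ is the unit group of the subalgebra $\{r\in\cR_x\mid[r,a]=0\}$. Thus $\cA$ is a linear stack, and bimodules on $\cX$ pull back to bimodules on $\cA$.

\subsection{Standard stacks}

We define three kinds of linear stacks, called {\em blocks of size $n$}. Each has a tautological bundle $U$ of rank $n$, and its algebra is a semisimple subalgebra of $\End(U)$.
\begin{itemize}
\item $\cB_n:=BGL_n$ $(n\geq1)$. Its algebra is $\End(U)$.
\item $\cT_n\subset[\Mat_n/GL_n]$ $(n\geq 1)$ is the open substack of matrices $x$ with distinct eigenvalues. It is open in the total space of the bimodule $\End(U)$ on $\cB_n$. Its algebra is $\CC[x]$. On $\cT_n$ we have a decomposition of bimodules
\[
 \End(U)=\cD\oplus\cD',\qquad \cD:=\CC[x],\quad\cD':=[x,\End(U)].
\]
In an eigenbasis of $x$, these are the diagonal and the off-diagonal matrices.
\item $\cP_n$ $(n\geq2)$ is the total space of $\cD'$ over $\cT_n$. At a general point its algebra is $\CC$.
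\end{itemize}

The sections $1,x,\ldots,x^{n-1}$ trivialize $\cD$. By (a), $\End(U)$ is generically trivial on $\cP_n$. Therefore
\begin{equation}\label{eq;matrices}
 [\Mat_1^{\,p}/GL_1]=\cB_1\times\Aff^p,\qquad
 [\Mat_n^{\,p}/GL_n]\sim\cP_n\times\Aff^{n+(p-2)n^2}\quad(n,p\geq2).
\end{equation}

A {\em standard stack} is a product of an affine space and finitely many blocks. Its {\em size} is the sum of the sizes of its blocks. We write $n_i$ and $U_i$ for the size and the tautological bundle of the $i$-th block.

A linear stack $\cX$ is called {\em elementary of size at most $N$} if $\overline{\cX}\sim\cS$ for a standard stack $\cS$ of size at most $N$. Products and nilpotent extensions of elementary stacks are elementary.

\begin{lem}\label{lem;rank}
Let $\cW$ be a vector bundle on a dense open substack of a standard stack. Let $J$ be a set of blocks such that the scalars of each block in $J$ act on $\cW$ with weight $1$ or with weight $-1$. Then $\prod_{i\in J}n_i$ divides $\rank\cW$.
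\end{lem}
\pf
Replace each block $\cP_n$ by $\Tot(\cD\oplus\cD')$, and pull back $\cW$. Then $\cW$ is defined on a dense open substack of $[V/G]$. Here $G=\prod GL_{n_i}$, and $V$ is a representation on which the center of $G$ acts trivially. Extend $\cW$ to an equivariant coherent sheaf $\cG$ on $V$ on which the scalars of the blocks in $J$ have the same weights. We have
\[
 \rank\cW=\sum_j(-1)^j\dim\Tor_j^{\cO_V}(\cG,\CC_0),
\]
where $\CC_0$ is the residue field at the origin. Each $\Tor_j$ is a representation of $G$ with the given weights.

Suppose that the scalars of $GL_n$ act with weight $\pm1$ on a representation of dimension $d$. The determinant of this representation is a power of $\det$, so $n$ divides $d$. An irreducible representation of $G$ is a tensor product of representations of the factors. The claim follows.
\hfill\qed

\section{The reduction of the affine bundles}

\subsection{The simple bimodules on a standard stack}

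\begin{lem}\label{lem;simple}
Let $\cW$ be a simple bimodule on a dense open substack of a standard stack. After shrinking, $\cW$ is isomorphic to one of the following:
\begin{enumerate}
\item $\Hom(U_j,U_i)$ with $i\neq j$;
\item $\End(U_i)$ for a block $\cB_n$;
\item $\cD$ or $\cD'$ for a block $\cT_n$;
\item the algebra $\cO$ of a block $\cP_n$.
\end{enumerate}
\end{lem}
\pf
Let $e_i$ be the unit of the algebra of the $i$-th block. Since $\cW$ is simple, $\cW=e_i\cW e_j$ for some $i,j$. At each point, $U_i$ is a faithful module over the semisimple algebra $e_i\cR$, so it contains every simple module. The same holds for $U_j$. Hence the bundle of bimodule homomorphisms from $\Hom(U_j,U_i)$ to $\cW$ is not zero. The inertia acts trivially on this bundle. By (a), it has a non-zero section after shrinking. Thus $\cW$ is generically a quotient of $\Hom(U_j,U_i)$.

If $i\neq j$, then $n_in_j$ divides $\rank\cW$ by Lemma \ref{lem;rank}. So we are in case 1.

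Let $i=j$. For $\cB_n$, the bimodule $\End(U)$ is simple. For $\cT_n$, pass to the $\mathfrak S_n$-covering which orders the eigenvalues. There $\End(U)$ is the sum of the $n^2$ lines spanned by the matrix units, and these are pairwise non-isomorphic bimodules. A sub-bimodule defined downstairs is the sum of an $\mathfrak S_n$-stable set of lines. The orbits of lines give $\cD$ and $\cD'$. For $\cP_n$, the inertia acts trivially on $\cW$, and every subbundle is a sub-bimodule. By (a), we are in case 4.
\hfill\qed

\subsection{The removal of the radical}

\begin{lem}\label{lem;radical}
Let $\cA\to\cX$ be an affine bimodule bundle modeled on a simple bimodule $\cW$. After shrinking, $\cW$ descends to a simple bimodule $\overline{\cW}$ on $\overline{\cX}$, and $\cA$ is a nilpotent extension either of $\overline{\cX}$ or of $\Tot(\overline{\cW})$.
\end{lem}
\pf
Since $\cN$ is nilpotent and $\cW$ is simple, we have $\cN\cW=\cW\cN=0$. So $\cW$ descends. For $\nu\in\cN$, we put
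\[
 \partial\nu:=[\nu,a]\in\cW,
\]
where $a$ is any local section of $\cA$. The result does not depend on $a$, because $\cN$ annihilates $\cW$. By (\ref{eq;comm}), we have
\[
 \partial(r\nu)=r[\nu,a]+[r,a]\nu=r\,\partial\nu,\qquad
 \partial(\nu r)=[\nu,a]r+\nu[r,a]=(\partial\nu)r.
\]
Thus $\partial:\cN\to\cW$ is a homomorphism of bimodules. After shrinking, it is surjective or zero. The group $1+\cN$ acts on $\cA$ by
\begin{equation}\label{eq;translation}
 (1+\nu)\,a\,(1+\nu)^{-1}=a+[\nu,a](1+\nu)^{-1}=a+\partial\nu.
\end{equation}

\vspace{.05in}\noindent{\bf Case (1)} Let $\partial$ be surjective. By (\ref{eq;translation}), $1+\cN$ acts transitively on the fibers of $\cA\to\cX$. Hence $\cA\to\overline{\cX}$ is a gerbe. Given $a$ and $r\in\cR$, choose $\nu\in\cN$ with $\partial\nu=[r,a]$. Then $r-\nu$ commutes with $a$. So the algebra of $\cA$ maps onto $\cR/\cN$, and the kernel lies in $\cN$. Thus $\cA$ is a nilpotent extension of $\overline{\cX}$.

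\vspace{.05in}\noindent{\bf Case (2)} Let $\partial=0$. By (\ref{eq;translation}), $\cA$ descends to an affine bundle on $\overline{\cX}$. By (b), it has a section $a_0$ after shrinking. As a global section of $\widetilde{\cW}$, $a_0$ commutes with $\cR$. So $a\mapsto a-a_0$ is an isomorphism of linear stacks $\cA\simeq\Tot(\cW)$. The centralizer of any $w\in\cW$ contains $\cN$, and its quotient by $\cN$ is the centralizer of $w$ in $\cR/\cN$. Thus $\Tot(\cW)\to\Tot(\overline{\cW})$ is a nilpotent extension.
\hfill\qed

\subsection{The reduction theorem}

\begin{thm}\label{thm;reduction}
Let $\cX$ be elementary of size at most $N$, and let $\cA\to\cX$ be an affine bimodule bundle. Then $\cA$ is elementary of size at most $N$.
\end{thm}
\pf
Let $\cA$ be modeled on $\cW\subset\widetilde{\cW}$. We use induction on $N$ and, for fixed $N$, induction on $\rank\cW$. There is nothing to prove if $\cW=0$. This includes the case $N=0$, where $\cR=0$.

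Suppose that, after shrinking, $\cW$ has a proper non-zero sub-bimodule $\cW'$. We may assume that it is a subbundle. Let $\cA'$ be the image of $\cA$ in $\Tot(\widetilde{\cW}/\cW')$. Then $\cA'\to\cX$ is an affine bimodule bundle modeled on $\cW/\cW'$. The morphism $\cA\to\cA'$ is one modeled on the pull-back of $\cW'$; it is defined by the tautological section of $\widetilde{\cW}/\cW'$ on $\cA'$. We apply the induction on the rank twice.

So let $\cW$ be simple. By Lemma \ref{lem;radical}, we may assume that $\cX$ is a standard stack $\cS$ and that $\cA=\Tot(\cW)$. We go through the cases of Lemma \ref{lem;simple}.

In case 2, a block $\cB_n$ is replaced by $\cT_n$. In case 3, either $\cS$ is multiplied by $\Aff^n$, or a block $\cT_n$ is replaced by $\cP_n$. In case 4, $\cS$ is multiplied by $\Aff^1$. Each time we get a standard stack of the same size.

It remains to treat $\cW=\Hom(U_j,U_i)$ with $i\neq j$. Let $\cS_0$ be obtained from $\cS$ by replacing the $i$-th and $j$-th blocks by $\cB_{n_i}$ and $\cB_{n_j}$. Let $\cA_0$ be the total space of $\Hom(U_j,U_i)$ over $\cS_0$. Then
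\[
 \cA=\cS\times_{\cS_0}\cA_0.
\]
By the definition of the blocks, $\cS$ is obtained from $\cS_0$ in at most four steps. Each step takes the total space of a bimodule and shrinks it. Pulling back these steps, we see that $\cA$ is obtained from $\cA_0$ in the same way.

Put $m:=\min(n_i,n_j)$ and $m':=\max(n_i,n_j)$. The linear maps of maximal rank form a dense orbit of $GL_{n_i}\times GL_{n_j}$. The endomorphism algebra of such a map is the algebra of endomorphisms of $\CC^{m'}$ which preserve a subspace of dimension or codimension $m$. Its semisimple quotient is $\Mat_m\times\Mat_{m'-m}$. Hence $\overline{\cA}_0$ is obtained from $\cS_0$ by replacing
\[
 \cB_m\times\cB_{m'}\quad\mbox{with}\quad\cB_m\times\cB_{m'-m},
\]
where $\cB_0$ is a point. Thus $\cA_0$ is elementary of size at most $N-m<N$. By the induction on $N$, applied to each step, so is $\cA$.
\hfill\qed

\begin{cor}\label{cor;simple}
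Let $\cX$ be an elementary stack whose algebra at a general point is $\CC$. Then $\cX\sim\cB_1\times\Aff^k$ or $\cX\sim\cP_n\times\Aff^k$ for some $k\geq0$ and $n\geq 2$.
\end{cor}
\pf
We have $\cX\sim\overline{\cX}$. A standard stack with algebra $\CC$ has exactly one block. This block is $\cB_1$, $\cT_1=\cB_1\times\Aff^1$, or $\cP_n$.
\hfill\qed

\section{The components of the stack of torsion-free sheaves}

\subsection{Filtered sheaves}

A sequence $\cU_\ast=(\cU_1,\ldots,\cU_l)$ of open substacks of $\Coh(X)$ is called {\em admissible} if, for all $G\in\cU_i$ and $G'\in\cU_j$,
\[
 \Hom(G,G')=0\quad(i<j),\qquad \Ext^2(G',G)=0\quad(i\leq j).
\]
In particular each $\cU_i$ is smooth, so its components are open. Let $\cF(\cU_\ast)$ be the stack of filtered sheaves
\[
 0=E_0\subset E_1\subset\cdots\subset E_l=E,\qquad G_i:=E_i/E_{i-1}\in\cU_i.
\]
By the first condition, every homomorphism between two such sheaves preserves the filtrations.

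\begin{lem}\label{lem;filtered}
The stack $\cF(\cU_\ast)$ is smooth. Its components are the stacks $\cF(\cY_\ast)$, where each $\cY_i$ is a component of $\cU_i$. If $v_i\in K(X)$ is the class of the sheaves in $\cY_i$, then
\begin{equation}\label{eq;dim}
 \dim\cF(\cY_\ast)=-\sum_{i\leq j}\chi(v_j,v_i).
\end{equation}
If every $\cY_i$ is elementary, then $\cF(\cY_\ast)$ is elementary.
\end{lem}
\pf
The case $l=1$ is clear. For $l>1$, consider the morphism
\[
 \cF(\cY_1,\ldots,\cY_l)\longrightarrow\cY:=\cF(\cY_1,\ldots,\cY_{l-1})\times\cY_l,
 \qquad E_\ast\longmapsto(E_{l-1},G_l).
\]
We have $\Ext^2(G_l,E_{l-1})=0$. So this morphism is the vector bundle stack with fibers $[\Ext^1(G_l,E_{l-1})/\Hom(G_l,E_{l-1})]$. It is smooth, and its fibers are irreducible of dimension $-\chi(G_l,E_{l-1})$. By induction, this proves all claims but the last.

Shrink $\cY$ so that these $\Hom$ and $\Ext^1$ spaces form vector bundles compatible with base change. The bundle $\cW$ of $\Ext^1$ spaces is a bimodule on $\cY$. The algebra $\End(E_{l-1})\times\End(G_l)$ acts on the left through the first factor and on the right through the second. Taking the extension class $\xi$ defines a gerbe $\cF(\cY_\ast)\to\Tot(\cW)$. We have the exact sequence
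\[
 0\to\Hom(G_l,E_{l-1})\to\End(E)\to\{(f,g)\mid f\xi=\xi g\}\to0,
\]
in which the first term is an ideal of square zero. So the gerbe is a nilpotent extension. By induction $\cY$ is elementary, and Theorem \ref{thm;reduction} applies.
\hfill\qed

\begin{lem}\label{lem;birational}
Let $\cX$ be a component of $\Coh(X)$, and let countably many admissible sequences be given. Assume that every sheaf in some dense open substack of $\cX$ has a filtration belonging to one of them. Then, for one of the sequences and some components $\cY_i\subset\cU_i$, forgetting the filtration gives $\cF(\cY_\ast)\sim\cX$.
\end{lem}
\pf
The stacks $\cF(\cY_\ast)$ are covered by countably many open substacks of finite type. Their images in $\Coh(X)$ are constructible. Since $\CC$ is uncountable, one image contains a dense subset of $\cX$. The closure of this image is irreducible, and $\cX$ is a component, so the closure is $\cX$. As $\cF(\cY_\ast)$ is reduced, we obtain a dominant representable morphism $\cF(\cY_\ast)\to\cX$.

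A sheaf has at most one filtration of this kind. So each fiber has at most one point. By generic smoothness, the morphism is an isomorphism over a dense open substack. On both sides the algebra is $\End(E)$.
\hfill\qed

\subsection{The sheaves which are semistable on the general fiber}

In this subsection, let $\pi:X\to\PP^1$ be a morphism whose general fiber is $\PP^1$. For $a\in\ZZ$, let $\cU(a)\subset\Coh(X)$ be the open substack of non-zero torsion-free sheaves whose restriction to a general fiber is a sum of copies of $\cO(a)$.

A homomorphism to a torsion-free sheaf vanishes if it vanishes on the general fiber. The canonical bundle has degree $-2$ on this fiber. Let $G\in\cU(a)$ and $G'\in\cU(a')$, and let $D$ be a divisor supported in fibers. By Serre duality, we obtain
\begin{equation}\label{eq;vanishing}
 \Hom(G,G')=0\quad(a>a'),\qquad\Ext^2(G',G(-D))=0\quad(a\geq a').
\end{equation}

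\begin{lem}\label{lem;restriction}
Let $D$ be a smooth curve contained in a fiber of $\pi$. The restriction morphism $\cU(0)\to\Coh(D)$ is smooth.
\end{lem}
\pf
A local equation of $D$ acts injectively on a torsion-free sheaf $E$. Hence restriction preserves flatness of families, and $\Ext^1_X(E,E|_D)=\Ext^1_D(E|_D,E|_D)$. Both stacks are smooth. The tangent map $\Ext^1(E,E)\to\Ext^1(E,E|_D)$ is surjective, because $\Ext^2(E,E(-D))=0$.
\hfill\qed

\subsubsection{The case of a $\PP^1$-bundle}

\begin{lem}\label{lem;minimal}
If $\pi$ is a $\PP^1$-bundle, every component $\cX$ of $\cU(0)$ is elementary.
\end{lem}
\pf
Let $r$ be the rank of the sheaves in $\cX$. We first show that $R^1\pi_\ast E=0$ for general $E\in\cX$.

Let $G$ be a coherent sheaf on $\PP^1$ of rank $r$ and degree $0$ with $H^1(G)\neq0$. Then $G=G'\oplus\cO(-b)^m$ with $b\geq2$ and $m\geq1$, where all line bundle summands of $G'$ have degree greater than $-b$. For fixed $b$ and $m$, these sheaves form a locally closed substack of $\Coh(\PP^1)$ of codimension
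\[
 -\chi\bigl(G',\cO(-b)^m\bigr)=m\bigl(mb+(r-m)(b-1)\bigr)\geq2.
\]
Apply Lemma \ref{lem;restriction} to each fiber. It follows that the closed subset
\[
 \bigl\{(E,t)\bigm|H^1(E|_{\pi^{-1}(t)})\neq0\bigr\}\subset\cX\times\PP^1
\]
has codimension at least two. So it does not dominate $\cX$. Since $E$ is flat over $\PP^1$, we get $R^1\pi_\ast E=0$ for general $E$.

For such $E$, the sheaf $A:=\pi_\ast E$ is a vector bundle. The map $\pi^\ast A\to E$ is an isomorphism on the general fiber, so it is injective. Its cokernel is supported in fibers and is annihilated by $R\pi_\ast$. Let $L$ be a line bundle of degree $-1$ on the fibers. By \cite{or}, the functors $\pi^\ast$ and $\pi^\ast(\,\cdot\,)\otimes L$ are fully faithful on the derived category, and the image of the second is the kernel of $R\pi_\ast$. Hence there is an exact sequence
\[
 0\longrightarrow\pi^\ast A\longrightarrow E\longrightarrow\pi^\ast T\otimes L\longrightarrow0,
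\]
where $T$ is a torsion sheaf on $\PP^1$.

Let $\cU_1$ consist of the sheaves $\pi^\ast A$ with $A$ a vector bundle. Let $\cU_2$ consist of the sheaves $\pi^\ast T\otimes L$ with $T$ torsion. They are open in $\Coh(X)$, since the vanishing of $R\pi_\ast(\,\cdot\otimes L)$ or of $R\pi_\ast$ is an open condition. They are isomorphic to the stacks of vector bundles and of torsion sheaves on $\PP^1$, and $\Ext^2$ vanishes inside each of them. The line bundles $L$ and $L\otimes K_X$ have negative degree on the fibers. Therefore
\[
 \Hom(\pi^\ast A,\pi^\ast T\otimes L)=0,\qquad
 \Ext^2(\pi^\ast T\otimes L,\pi^\ast A)=\Hom(\pi^\ast A,\pi^\ast T\otimes L\otimes K_X)^{\vee}=0.
\]
So $(\cU_1,\cU_2)$ is admissible.

A general vector bundle on $\PP^1$ is $\cO(c)^m\oplus\cO(c+1)^{m'}$. Thus a component $\cY$ of $\cU_1$ satisfies $\overline{\cY}\sim\cB_m\times\cB_{m'}$. A general torsion sheaf of length $m$ is the structure sheaf of $m$ distinct points of $\Aff^1$. Thus a component of $\cU_2$ is a point or is equivalent to some $\cT_m$. We conclude by Lemmas \ref{lem;filtered} and \ref{lem;birational}.
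\hfill\qed

\subsubsection{Blowing up}

\begin{prop}\label{prop;fiber}
For any $\pi$ and $a$, every component $\cX$ of $\cU(a)$ is elementary.
\end{prop}
\pf
The surface $X$ is an iterated blow-up of a $\PP^1$-bundle over $\PP^1$. So it has a line bundle of degree one on the general fiber, and we may assume $a=0$. We use induction on the number of blow-ups, starting from Lemma \ref{lem;minimal}. Let $\sigma:X\to X'$ contract a $(-1)$-curve $C$ in a fiber to a point $x$.

By Lemma \ref{lem;restriction}, a general $E\in\cX$ satisfies $E|_C\simeq\cO(b)^{r-k}\oplus\cO(b-1)^k$ for fixed $b$ and $k$. In particular $E$ is locally free near $C$. Tensoring with $\cO_X(bC)$ preserves $\cU(0)$, so we may assume $b=0$. Define $E_1$ by
\[
 0\longrightarrow E_1\longrightarrow E\longrightarrow\cO_C(-1)^k\longrightarrow0.
\]
Then $E_1|_C$ is an extension of $\cO_C^{r-k}$ by $\cO_C(-1)^k\otimes\cO_X(-C)=\cO_C^k$. Hence it is trivial.

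Let $\cU_1\subset\cU(0)$ be the open substack of sheaves with trivial restriction to $C$. A vector bundle near $C$ which is trivial on $C$ is a pull-back. So $\sigma^\ast$ identifies $\cU_1$ with the open substack of sheaves which are locally free at $x$ in the stack $\cU(0)$ of $X'$. By induction, the components of $\cU_1$ are elementary.

The sheaf $\cO_C(-1)^k$ has no higher self-extensions. So it forms an open substack $\cU_2\simeq\cB_k$. For $G\in\cU_1$ we have
\[
 \Hom(G,\cO_C(-1))=0,\qquad\Ext^2(\cO_C(-1),G)=\Hom(G,\cO_C(-2))^{\vee}=0.
\]
Together with (\ref{eq;vanishing}), this shows that $(\cU_1,\cU_2)$ is admissible. We conclude by Lemmas \ref{lem;filtered} and \ref{lem;birational}.
\hfill\qed

\subsection{The general case}

\begin{thm}\label{thm;main}
Let $X$ be a smooth projective rational surface, and let $\cX$ be a component of the stack of torsion-free sheaves of class $v\neq 0$.
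\begin{enumerate}
\item $\cX$ is elementary.
\item If a general sheaf in $\cX$ is simple, then $\cX\sim[\Mat_n^{\,p}/GL_n]$ for some divisor $n$ of $h(v)$. Here $n=1$ and $p\geq0$, or $n\geq2$ and $p\geq2$.
\item For any ample $H$, every component of $M_H^s(v)$ is birational to $Z(n,p)$ for such a pair $(n,p)$.
\end{enumerate}
\end{thm}
\pf
Suppose that $X=\PP^2$. Blow up a point at which a general sheaf in $\cX$ is locally free. As in the proof of Proposition \ref{prop;fiber}, pull-back identifies $\cX$ birationally with a component on the blow-up. It does not change $h(v)$. Every other rational surface has a morphism $\pi:X\to\PP^1$ with general fiber $\PP^1$. So we may assume that $\pi$ is given.

\vspace{.05in}\noindent
(1) Let $E$ be a torsion-free sheaf. Take the Harder--Narasimhan filtration of $E$ on the generic fiber of $\pi$, and extend it to a filtration of $E$ by saturated subsheaves. The graded pieces lie in $\cU(a_1),\ldots,\cU(a_l)$ for some integers $a_1>\cdots>a_l$. This sequence is admissible by (\ref{eq;vanishing}). By Lemma \ref{lem;birational}, we have $\cX\sim\cF(\cY_\ast)$ for some such sequence and some components $\cY_i\subset\cU(a_i)$. The claim follows from Proposition \ref{prop;fiber} and Lemma \ref{lem;filtered}.

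\vspace{.05in}\noindent
(2) We apply Corollary \ref{cor;simple}. If $\cX\sim\cB_1\times\Aff^k$, we take $n=1$ and $p=k$. Suppose that $\cX\sim\cP_n\times\Aff^k$ with $n\geq2$.

By the proof of (1), the graded pieces $G_i$ form flat families over a dense open substack of $\cX$. Let $v_i$ be their classes, and let $W$ be a vector bundle on $X$. After shrinking, the spaces $\Ext^j(W,G_i)$ form vector bundles on which the scalars act with weight one. By Lemma \ref{lem;rank}, $n$ divides $\chi(W,v_i)$. Since $W$ is arbitrary and the Euler form is unimodular, we get $v_i\in n\cdot K(X)$.

In particular $n$ divides $h(v)$. Moreover, by (\ref{eq;dim}), $n^2$ divides
\[
 \dim\cX=\dim\cP_n+k=n^2-n+k.
\]
Since $k\geq0$ and $n<n^2$, we have $k=n+(p-2)n^2$ for an integer $p\geq2$. Now we apply (\ref{eq;matrices}).

\vspace{.05in}\noindent
(3) The stable sheaves of class $v$ form an open substack of $\Coh(X)$, which is a $\mathbb G_m$-gerbe over $M^s_H(v)$. So the claim follows from (2) by passing to coarse spaces.
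\hfill\qed

\subsection{The proof of Corollary \ref{cor;B}}\label{subsection;rational}

Claims 1 and 2 follow from Theorem \ref{thm;main} and the results on $Z(n,p)$ quoted in the introduction.

A universal sheaf over a dense open subset of $M$ trivializes the gerbe there. So it gives a line bundle of weight one. By Lemma \ref{lem;rank} and (\ref{eq;matrices}), we have $n=1$. This proves claim 3.

For claim 4, consider the direct sum morphisms $\prod_i\Sym^{m_i}(M_i)\to M_H(v)$. Here the $M_i$ are distinct components of moduli spaces of stable sheaves which have the reduced Hilbert polynomial of $v$. There are countably many such morphisms, and their images cover $M_H(v)$. So a given component of $M_H(v)$ is the closure of one image. Remove from each $M_i$ the points which lie on another component. Then the morphism is injective, because the stable summands of a polystable sheaf are unique. Hence it is birational onto the component. Each $M_i$ is rational by claim 2. Symmetric powers of rational varieties are rational by Mattuck \cite{mat}.
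\hfill\qed

\section{The size of the matrices}

In this section we assume $K_X\cdot H<0$. We put $h:=h(v)$ and $r:=\rank(v)$.

\subsection{The class of a stable point}

Let $\cM$ be the stack of $H$-semistable sheaves of class $v$, and let $\cE$ be the universal sheaf on $\cM\times X$. For $E,E'\in\cM$ we have $\Ext^2(E,E')=\Hom(E',E\otimes K_X)^\vee=0$. So $\cM$ is smooth.

The construction of $M_H(v)$ presents $\cM$ as the quotient stack of the semistable locus of a projective scheme by a general linear group \cite[Chapter 4]{hl}. Hence every coherent sheaf on $\cM$ has a finite locally free resolution. Since $M_H(v)$ is projective, the Euler characteristic $\chi(\cM,\,\cdot\,)$ is defined on the Grothendieck ring $K(\cM)$.

Fix a stable sheaf $E_0\in\cM$, and let $\iota:B\mathbb G_m\to\cM$ be the corresponding closed immersion. Let $\CC(-j)$ be the character of weight $-j$. The next lemma adapts the diagonal argument of Ellingsrud--Str\o{}mme \cite{es2} and Kaledin--Lehn--Sorger \cite{kls}, which goes back to Mukai.

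\begin{lem}\label{lem;point}
For all large $j$, the class $j\cdot[\iota_\ast\CC(-j)]$ lies in $h\cdot K(\cM)$.
\end{lem}
\pf
Let $q:\cM\times X\to\cM$ be the projection. The complex $Rq_\ast R\mathcal{H}om(E_0,\cE)$ is represented by a map $A\to B$ of vector bundles of weight one, placed in degrees $0$ and $1$. Its class depends additively on $[E_0]=v\in h\cdot K(X)$. Hence
\[
 [A^\vee]-[B^\vee]=h\cdot c\qquad\mbox{for some } c\in K(\cM).
\]

Let $P\to\cM$ be the bundle of lines in $A$. The map $\cO_P(-1)\to A\to B$ is a section of $B\otimes\cO_P(1)$. Its zero locus classifies families of sheaves in $\cM$ together with a fiberwise non-zero map from a twist of $E_0$ by a line bundle on the base. Such a map is an isomorphism, because $E_0$ is stable and the target is semistable of the same class. So the zero locus is $B\mathbb G_m$, and $\cO_P(1)$ restricts to $\CC(-1)$ on it. We have $\dim\cM=-\chi(v,v)=\rank B-\rank A$. So the codimension of the zero locus is
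\[
 (\dim\cM+\rank A-1)-(-1)=\rank B.
\]
Hence the Koszul complex of the section is a resolution. Tensor it with $\cO_P(j)$ for $j\geq\rank B$, and push it forward to $\cM$. We obtain
\[
 [\iota_\ast\CC(-j)]=\sum_i(-1)^i\bigl[\Lambda^iB^\vee\otimes\Sym^{j-i}A^\vee\bigr].
\]

Let $s_t$ be the homomorphism from $K(\cM)$ to $1+tK(\cM)[[t]]$ with $s_t([V])=\sum_i[\Sym^iV]t^i$ for vector bundles $V$. The right hand side is the coefficient of $t^j$ in $s_t(hc)=s_t(c)^h$. The derivative of this series is divisible by $h$, which proves the lemma.
\hfill\qed

\subsection{The determination of $n$ and $p$}

\begin{thm}\label{thm;size}
Assume that $K_X\cdot H<0$. For every component of $M^s_H(v)$, the integers in Theorem {\rm\ref{thm;main}} are $n=h$ and $p=1-\chi(v,v)/h^2$.
\end{thm}
\pf
Let $\cX\subset\cM$ be the corresponding component, and choose the stable sheaf $E_0$ in $\cX$. Since $\cX\sim[\Mat_n^{\,p}/GL_n]$, a dense open substack of $\cX$ has a vector bundle $U$ of rank $n$ and weight one. The determinant of the derived restriction of $\cE$ to $\cM\times\{x\}$, for a point $x\in X$, is a line bundle $\Lambda$ of weight $r$.

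Take $j=1+mr$ with $m$ large. Extend $U\otimes\Lambda^{\otimes m}$ to a coherent sheaf $\cG$ of weight $j$ on $\cM$. Since $\cM$ is smooth, $L\iota^\ast\cG$ is a perfect complex of rank $n$ and weight $j$. Thus
\[
 \chi\bigl(\cM,[\cG]\cdot[\iota_\ast\CC(-j)]\bigr)=\chi\bigl(B\mathbb G_m,L\iota^\ast\cG\otimes\CC(-j)\bigr)=n.
\]
By Lemma \ref{lem;point}, $h$ divides $jn$. As $h$ divides $r$, it is prime to $j$. So $h$ divides $n$. By Theorem \ref{thm;main}, $n$ divides $h$. Hence $n=h$. Finally, $(p-1)h^2=\dim\cX=-\chi(v,v)$.
\hfill\qed

\end{document}
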